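\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\hE}{\widehat{\mathcal E}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ext}{\mathcal{E}xt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
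\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Riemann's problem for holonomic systems]
{Riemann's problem for holonomic systems on projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study holonomic systems, regular or not, with prescribed microlocal
singularities on a smooth projective variety of dimension $n\ge2$.
We show that an irreducible system is determined by any non-zero direct
summand of its singularities on which the tautological line bundle is
positive. For $n\ge 3$, singularities on which this bundle is ample can be
prescribed arbitrarily, and they have a unique minimal realization.
On the flag varieties of every simple group not of type $A_1$, $A_2$ or $B_2$,
holonomic systems modulo trivial ones are equivalent to their singularities,
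with no positivity condition.
\end{abstract}
\maketitle

\section{Introduction}
Riemann characterized the hypergeometric function by its behavior at the
singular points. In one variable such a characterization is exceptional.
Most equations have accessory parameters, and those without them are the
rigid ones studied by Katz \cite{Kz}.

The known examples in several variables behave differently. Riemann's problem
was solved by Picard for Appell's $F_1$ and by Terada \cite{Te} for
Lauricella's $F_D$, and the rigidity of the other systems of Appell is studied
in \cite{HU} and \cite{HK}. Kaneko, Matsumoto and Ohara \cite{KMO} found the
circuit matrices of a system of rank $9$ from its reflection along a cubic
curve and its restrictions to the coordinate axes. Yet the restriction of that
system to a general line has $50$ accessory parameters. These results are
proved case by case, by using relations in the fundamental group of the
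complement of a particular divisor.

In this paper, we treat Riemann's problem on an arbitrary smooth projective
variety $X$ of dimension $n\ge 2$, and we allow irregular singularities.
Following Sato, Kawai and Kashiwara \cite{SKK}, we regard the singularities of
a system $M$ as its formal microlocalization $\mu M$ on the projective
cotangent bundle $P^*X$. This is a local object, which discards the
non-singular part of $M$ near every point. For an irreducible regular system
it records the vanishing cycles and the way they are attached to each other.
We call an object of this kind a \emph{singular datum}. We ask whether a
singular datum comes from a system, and whether it determines the system.
The answers depend on the tautological line bundle $L$ on its support
$\La\subset P^*X$. If $\La$ is the conormal variety of a smooth divisor, then
$L|_\La$ is the normal bundle.

We prove the uniqueness in Theorem \ref{th:unique} and Corollary
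\ref{cor:simple}. An irreducible system $M$ is determined by any non-zero
direct summand of $\mu M$ on whose support $L$ is nef and is not numerically
trivial on any component. Thus its rank, monodromy and Stokes data, and also
its remaining singularities, involve no accessory parameters.

We prove the existence in Theorem \ref{th:exist}. If $n\ge3$ and $L|_\La$ is
ample, then every singular datum on $\La$ is a direct summand of $\mu M$ for a
unique minimal algebraic holonomic system $M$. The other summand vanishes when
the tangent bundle of $X$ is nef. In Theorem \ref{th:flag} we remove the
ampleness for the flag varieties of all simple groups not of type $A_1$, $A_2$
or $B_2$, and obtain an equivalence of categories. This covers the
Grassmannians of subspaces of $\C^r$ for $r\ge4$, on which the hypergeometric
systems of Aomoto and Gel'fand are defined. In \S\ref{sec:examples} we
specialize to regular systems. We also show by examples that uniqueness fails
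without positivity, that existence fails for $n=2$, and that additional
singularities can be forced. Note that a singular datum contains more than the
conjugacy classes of local monodromies, and that our theorems do not give
circuit matrices explicitly.

The closest earlier result is the codimension-three theorem of Kashiwara and
Vilonen \cite{KV}. It extends a holonomic microdifferential module across a
subset of codimension three in its support, whereas we have to supply the zero
section of $T^*X$. Our plan follows Grothendieck's algebraization of formal
sheaves along an ample divisor \cite{Gr}, and a quantized argument of this
kind is used for nilpotent orbits in \cite{LY}. Two new difficulties arise.
The graded sheaf of a singular datum need not satisfy Grothendieck's depth
condition (compare \cite{BJ} in the commutative case). We replace this
condition by the vanishing of the trace of a commutator, an idea taken from
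Gabber's proof of involutivity \cite{Ga}. Moreover, a general $X$ has no global
vector fields, and $L$ is positive only along $\La$. We handle this in
\S\ref{sec:exist} by a uniform bound for Castelnuovo--Mumford regularity.

\section{Singular data}
\label{sec:data}
Let $X$ be a connected smooth complex projective variety of dimension $n\ge2$,
with a fixed projective embedding. We set $Y=P^*X$, with the projection
$\pi:Y\to X$ and the line bundle $L$ such that $\pi_*L^k=\mathrm{Sym}^kT_X$.
Sheaves on $Y$ are analytic, and $\cD_X$-modules are algebraic. We identify
algebraic and analytic coherent $\cO_X$-modules. A subscript $m$ on a sheaf
denotes the tensor product on the left with $\cO_X(m)$.

Let $\hE$ be the sheaf of formal microdifferential operators on $Y$. We write
$\hE(k)$ and $\cD(k)$ for the operators of order $\le k$ in $\hE$ and $\cD_X$,
and set $\cA=\hE(0)$. Then $\hE(k)/\hE(k-1)=L^k$. We refer to \cite{SKK},
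\cite{K2} and \cite[\S2]{KV} for the standard facts used in this section.

A \emph{lattice} of a coherent $\hE$-module $\cM$ is a coherent
$\cA$-submodule $\cN$ which generates it. For a lattice, we set
$$\cN(k)=\hE(k)\cN,\qquad \cG=\cN/\cN(-1),\qquad
\cG(k)=\cN(k)/\cN(k-1)=\cG\otimes L^k.$$
Then $\cG$ is a coherent $\cO_Y$-module with the same support as $\cM$, and
$\cN=\varprojlim_j\cN/\cN(-j)$.

A \emph{singular datum} is a holonomic $\hE$-module on $Y$ which has a lattice.
Its support $\La$ is Legendrian, of pure dimension $n-1$. Coherent submodules
and quotients of a singular datum are singular data, with the induced lattices.

For a holonomic $\cD_X$-module $M$, we set
$\mu M=\hE\otimes_{\pi^{-1}\cD_X}\pi^{-1}M$ and denote its support by $\La(M)$.
The functor $\mu$ is exact. We have $\mu M=0$ if and only if $M$ is a
\emph{connection}, that is, coherent over $\cO_X$. A good filtration $F(k)$ of
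$M$ gives a lattice $\cN=\sum_k\hE(-k)F(k)$ of $\mu M$, for which $\cG$ is the
sheaf associated with $\mathrm{gr}\,M$. Hence Serre's theorems give
\begin{equation}
\label{eq:polar}
F(l)/F(k)\simeq\pi_*\big(\cN(l)/\cN(k)\big)\qquad(l\ge k\gg0).
\end{equation}

\begin{remark}
Take an analytic open covering of $X$ and a regular holonomic system on each
of its members. Suppose that these are identified modulo connections on the
overlaps, compatibly on triple overlaps. Then their microlocalizations glue,
and the result has a lattice by \cite[Theorem 5.1.6]{KK}. Thus prescribing a
singular datum is analogous to prescribing principal parts in the first Cousin
problem. The rank of the system is not prescribed.
\end{remark}

A \emph{realization} of a singular datum $\cM$ is a holonomic $\cD_X$-module
$M$ with morphisms $\sigma:\cM\to\mu M$ and $\e:\mu M\to\cM$ such that
$\e\sigma=\id$. Thus $\mu M\simeq\cM\oplus\ker\e$. It is \emph{minimal} if
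\begin{enumerate}
\item[(M1)] no submodule $M'\ne0$ of $M$ satisfies $\e(\mu M')=0$;
\item[(M2)] no submodule $M'\ne M$ of $M$ satisfies $\sigma(\cM)\subset\mu M'$.
\end{enumerate}

\begin{lemma}
\label{lem:minimal}
Every realization has a subquotient which is a minimal realization.
\end{lemma}
\begin{proof}
Since $M$ has finite length, there is a minimal submodule $M'$ with
$\sigma(\cM)\subset\mu M'$. Divide it by its largest submodule $M''$ with
$\e(\mu M'')=0$.
\end{proof}

We call a lattice \emph{pure} if no non-zero local section of $\cG$ has support
of dimension less than $n-1$.

\begin{lemma}
\label{lem:pure}
Every singular datum $\cM$ has a pure lattice.
\end{lemma}
\begin{proof}
Take any lattice $\cN$. The image $\cN'$ of $\ext^n_\cA(\cN,\cA)$ is a lattice
of the dual module $\cM^*=\ext^n_{\hE}(\cM,\hE)$. Its graded sheaf $\cG'$ has
support of codimension $n$. Therefore $\ext^{i}_{\cO_Y}(\cG',\cO_Y)$ vanishes
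for $i<n$ and is of pure dimension $n-1$ for $i=n$. Put
$\cN''=\ext^n_\cA(\cN',\cA)$. The sequence $0\to\hE(-1)\to\cA\to\cO_Y\to0$
yields an exact sequence
$$0\to\hE(-1)\otimes_\cA\cN''\to\cN''\to\ext^n_{\cO_Y}(\cG',\cO_Y).$$
Hence $\cN''$ embeds in $\cM^{**}=\cM$ as a pure lattice.
\end{proof}

We say that $\La$ is \emph{nef} if $L|_\La$ is nef. We say that it is
\emph{positive} if, moreover, $L$ is not numerically trivial on any of its
irreducible components $\La_i$.

We recall some properties of an $m$-regular coherent sheaf $P$ on a projective
space; see \cite[\S1.8]{La}. The sheaf $P_m$ is globally generated and has no
higher cohomology. The maps $\Gamma(\cO(c))\otimes\Gamma(P_m)\to\Gamma(P_{m+c})$
are surjective for $c\ge0$. The kernel of $\Gamma(P_m)\otimes\cO(-m)\to P$ is
$(m+1)$-regular.

\begin{lemma}
\label{lem:regular}
Let $\cN$ be a lattice of a singular datum with nef support. There are $k_0$
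and $m_0$ such that the following hold for all $k\ge k_0$.
\begin{enumerate}
\item $R^i\pi_*\cG(k)=0$ for $i>0$, and the maps $\pi^*\pi_*\cG(k)\to\cG(k)$
and $T_X\otimes\pi_*\cG(k)\to\pi_*\cG(k+1)$ are surjective.
\item The sheaf $\pi_*\cG(k)$ is $m_0$-regular.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) holds because $L$ is $\pi$-ample. For (2), choose $c>0$ such that
$A=L\otimes\pi^*\cO_X(c)$ is ample. We apply Fujita's vanishing theorem
\cite[Theorem 1.4.35]{La} on the scheme-theoretic support of $\cG$. It gives an
integer $a$ such that $\cG\otimes A^a\otimes B$ has no higher cohomology for
any nef line bundle $B$. Thus $\cG_m(k)$ has no higher cohomology for $k\ge a$
and $m\ge ac$, and we can take $m_0=ac+n$.
\end{proof}

On homogeneous varieties, positivity is usually automatic. By a \emph{flag
variety} we mean a projective homogeneous space of a simply connected simple
group. We denote its Lie algebra by $\fg$ and its dual Coxeter number by
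$h^\vee$. The moment map gives $\f:Y\to\P(\fg^*)$ with $L=\f^*\cO(1)$, and
$(\pi,\f)$ is a closed embedding.

\begin{proposition}
\label{prop:homog}
Let $\La_i\subset Y$ be an irreducible Legendrian subvariety.
\begin{enumerate}
\item If $X$ is a flag variety, then $\dim\f(\La_i)\ge h^\vee-2$. Hence $\La_i$
is positive if $\fg$ is not of type $A_1$, and $\dim\f(\La_i)\ge2$ if $\fg$ is
not of type $A_1$, $A_2$ or $B_2$.
\item If $X$ is an abelian variety with no elliptic quotient, then $\La_i$ is
positive.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The cone $S\subset\fg^*$ over $\f(\La_i)$ consists of nilpotent elements,
so a non-zero coadjoint orbit $O$ meets it in a dense open subset. The moment
map preserves Poisson brackets, and the cone over $\La_i$ is Lagrangian. Thus
the ideal of $S$ is closed under the bracket, and $S\cap O$ is coisotropic in
$O$. We obtain $2\dim S\ge\dim O\ge 2h^\vee-2$, the last number being the
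dimension of the minimal nilpotent orbit.

(2) The bundle $L$ is the pull back of $\cO(1)$ by the Gauss map
$Y\to\P^{n-1}$. If this map were constant on $\La_i$, then $\pi(\La_i)$ would be
a translate of an abelian subvariety of codimension one.
\end{proof}

\section{Uniqueness of a system with given singularities}
\label{sec:unique}
In this section, $\cM$ is a singular datum with positive support $\La$. We fix
a pure lattice $\cN$, and set
$$V_m(k)=\Gamma(Y,\cN_m(k)),\qquad V_m=\Gamma(Y,\cM_m)=\bigcup_kV_m(k).$$

\begin{lemma}
\label{lem:growth}
We have $\dim V_m(k)=O((m+k+1)^n)$ for $m,k\ge0$.
\end{lemma}
\begin{proof}
Let $A$ be an ample line bundle on $Y$. Since the lattice is pure, $\cG$ has a
finite filtration whose quotients are torsion-free sheaves on components
$\La_i$. Each quotient embeds in a direct sum of copies of $A^c|_{\La_i}$ for
some $c$. Positivity gives $L\cdot A^{n-2}\cdot\La_i>0$. A line bundle with a
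non-zero section has non-negative degree, so there is a constant $C$ such that
$\Gamma(\cG_m(j))=0$ for $j<-C(m+1)$. For $-C(m+1)\le j\le k$, the dimension of
$\Gamma(\cG_m(j))$ is $O((m+k+1)^{n-1})$. Since $\bigcap_j\cN(j)=0$, summing
over $j$ proves the lemma.
\end{proof}

Let $\cV$ be the quasi-coherent algebraic sheaf on $X$ associated with the
graded module $\bigoplus_{m\ge0}V_m$. We give it the structure of a
$\cD_X$-module. Cover $X$ by finitely many open sets $U_h=\{h\ne0\}$, where the
linear forms $h$ do not vanish identically on any $\pi(\La_i)$. The leading term
of a non-zero element of $V_m$ has some $\La_i$ in its support. Hence the
restriction to $\pi^{-1}U_h$ is injective, and
$$\cV(U_h)=\bigcup_mh^{-m}V_m\subset\Gamma(\pi^{-1}U_h,\cM).$$
The same holds on the intersections of these open sets. In particular
$\Gamma(X,\cV_m)=V_m$.

On each $U_h$, choose finitely many functions generating the algebra $\cO(U_h)$
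and finitely many vector fields generating $T_X$. There is $c\ge1$ such that,
for each of these operators $v$ and all $m$, the operator $h^{m+c}\circ v\circ
h^{-m}$ from $\cO_X(m)$ to $\cO_X(m+c)$ is regular on $X$. Thus we have
\begin{equation}
\label{eq:vector}
v\big(h^{-m}V_m(k)\big)\subset h^{-m-c}\,V_{m+c}(k+1).
\end{equation}
This makes $\cV$ a $\cD_X$-module. For a coherent $\cD_X$-module $M$, we have
\begin{equation}
\label{eq:adjoint}
\Hom_{\cD_X}(M,\cV)=\Hom_{\hE}(\mu M,\cM).
\end{equation}
Indeed, a map $M\to\cV$ gives compatible maps
$M(U_h)\to\Gamma(\pi^{-1}U_h,\cM)$, and a map $\mu M\to\cM$ gives maps
$\Gamma(X,M_m)\to V_m$. These constructions are inverse to each other.

\begin{proposition}
\label{prop:kernel}
Let $M$ be a coherent $\cD_X$-submodule of $\cV$, and let $\e:\mu M\to\cM$
correspond to the inclusion.
\begin{enumerate}
\item The module $M$ is holonomic.
\item The kernel of $\e$ has no non-zero coherent submodule with nef support.
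In particular, $\e$ is injective if $T_X$ is nef.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Apply all words of length $\le k$ in the operators $v$ to a finite set of
generators of $M(U_h)$. By \eqref{eq:vector} and Lemma \ref{lem:growth}, the
results span a space of dimension $O(k^n)$. Hence the characteristic variety
has dimension at most $n$.

(2) Suppose that $\cK\ne0$ is such a submodule. Take a good filtration $F(k)$
of $M$ with its lattice $\cN'$, and put $\cK(k)=\cK\cap\cN'(k)$. Fix large $k$
and $m$. By Lemma \ref{lem:regular}, the sheaves $\pi_*(\cK(j)/\cK(j-1))$ for
$j>k$ are non-zero and $m$-regular. Therefore
$W=\Gamma(Y,\cK_m/\cK_m(k))$ is infinite dimensional. By \eqref{eq:polar}, it is
a subspace of $\Gamma(X,M_m/F_m(k))$. Since $H^1(X,F_m(k))$ is finite
dimensional, the sections $s\in\Gamma(X,M_m)$ whose class lies in $W$ form an
infinite dimensional space.

Such a section lies locally in $\cK_m+\cN'_m(k)$. Choose $d$ with
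$\e(\cN')\subset\cN(d)$. Then $\e(s)\in V_m(k+d)$. But $s\mapsto\e(s)$ is the
inclusion $\Gamma(X,M_m)\subset V_m$. This contradicts Lemma \ref{lem:growth}.
\end{proof}

\begin{theorem}
\label{th:unique}
Let $(M,\sigma,\e)$ and $(M',\sigma',\e')$ be minimal realizations of singular
data $\cM$ and $\cM'$ with positive supports. For every morphism
$f:\cM'\to\cM$, there is a unique morphism $g:M'\to M$ such that
$$\e\circ\mu g=f\circ\e',\qquad \mu g\circ\sigma'=\sigma\circ f.$$
In particular, a minimal realization of $\cM$ is unique up to a unique
isomorphism.
\end{theorem}
\begin{proof}
By (M1), the map $M\to\cV$ corresponding to $\e$ is injective. By
\eqref{eq:adjoint}, the first equation forces $g$ to be the map $M'\to\cV$
corresponding to $f\e'$. Put $M''=M+g(M')\subset\cV$. The morphism
$$\mu g\circ\sigma'-\sigma\circ f:\cM'\to\mu M''$$
takes values in the kernel of $\mu M''\to\cM$, and its image has nef support.
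It vanishes by Proposition \ref{prop:kernel}. Since $\mu$ is exact, we obtain
$\sigma'(\cM')\subset\mu(g^{-1}(M))$. Hence $g(M')\subset M$ by (M2).
\end{proof}

\begin{cor}
\label{cor:simple}
Let $M$ be an irreducible holonomic $\cD_X$-module, and let $\cM\ne0$ be a
direct summand of $\mu M$ with positive support.
\begin{enumerate}
\item If $M'$ is an irreducible holonomic $\cD_X$-module and $\mu M'$ has a
direct summand isomorphic to $\cM$, then $M'\simeq M$.
\item The endomorphisms of $\cM$ are scalars. In particular, at most one
connected component of $\La(M)$ is positive.
\end{enumerate}
\end{cor}
\begin{proof}
Both $M$ and $M'$ are minimal realizations of $\cM$. An endomorphism of $\cM$ is
$\e\circ\mu g\circ\sigma$ for an endomorphism $g$ of $M$, and $g$ is a scalar.
For the last claim, restrict $\mu M$ to the union of the positive connected
components.
\end{proof}

Let $\mathrm{Hol}'(X)$ be the quotient of the category of holonomic
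$\cD_X$-modules by the Serre subcategory of connections.

\begin{cor}
\label{cor:faithful}
Let $X$ be a flag variety, or an abelian variety with no elliptic quotient, of
dimension $n\ge2$. Then $\mu$ is fully faithful on $\mathrm{Hol}'(X)$, and
$\La(M)$ is connected for every irreducible holonomic $M$.
\end{cor}
\begin{proof}
The bundle $T_X$ is nef, and all supports are positive by Proposition
\ref{prop:homog}. The functor is faithful because it is exact and kills only
connections. Put $\cM=\mu M$ and take $f:\mu M'\to\cM$. Let $u:M\to\cV$ and
$g:M'\to\cV$ correspond to $\id$ and $f$, and put $M''=u(M)+g(M')$. By
Proposition \ref{prop:kernel}, the map $\mu M''\to\cM$ is injective, so it is
the inverse of $\mu u$. Thus $u:M\to M''$ is invertible in $\mathrm{Hol}'(X)$,
and $f=\mu(u^{-1}g)$. The connectedness follows from Corollary
\ref{cor:simple}.
\end{proof}

\section{Lifting of polar parts}
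\label{sec:lift}
So far nothing prevents $V_m$ from being zero. In this section, we construct
global sections under either of the following assumptions:
\begin{enumerate}
\item[(A)] $n\ge3$ and $L|_\La$ is ample;
\item[(B)] $X$ is a flag variety and $\fg$ is not of type $A_1$, $A_2$ or $B_2$.
\end{enumerate}
In both cases $\La$ is positive, and we keep the notation of
\S\ref{sec:unique}.

We treat the two cases together. In case (A), we put $Y'=Y$, $\f=\id$ and
$L'=L$. In case (B), we put $Y'=\P(\fg^*)$ and $L'=\cO(1)$, with $\f$ as in
\S\ref{sec:data}. Then $L=\f^*L'$, the bundle $L'$ is ample on $\f(\La)$, and
$\pi^*\cO_X(1)$ is $\f$-ample. We fix $m$ so large that $R^i\f_*\cG_m=0$ for
$i>0$, and set
$$\cF=\f_*\cG_m,\qquad\cF(k)=\cF\otimes L'^k,\qquad
\cQ(k,j)=\f_*\big(\cN_m(k)/\cN_m(j)\big)\quad(j\le k).$$
The sheaf $\cQ(k,j)$ is a successive extension of $\cF(j+1),\dots,\cF(k)$. Since
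the lattice is pure and $\dim\f(\La_i)\ge2$, no non-zero local section of $\cF$
has support of dimension $\le1$.

Put $r=\dim Y'$ and $\cW^q=\ext^{r-q}(\cF,\omega_{Y'})$. By the last property,
$\cW^0=0$ and the support $Z$ of $\cW^1$ is finite. Serre's duality and vanishing
theorems show that $H^q(Y',\cF(k))$ is dual to $\Gamma(Y',\cW^q\otimes L'^{-k})$
for $k\ll0$. By local duality \cite{BS}, the group $H^q_Z(\cF(k))$ is the
topological dual of the sum of the stalks of $\cW^q\otimes L'^{-k}$ over $Z$, and
the map $H^q_Z\to H^q$ is the transpose of the restriction. Let $I_Z$ be the
ideal of $Z$. We obtain the following.
\begin{enumerate}
\item[(D1)] The space $H^1_Z(\cF(k))$ has a finite dimension independent of $k$.
It maps isomorphically to $H^1(Y',\cF(k))$ for $k\ll0$.
\item[(D2)] For fixed $s$ and $k\ll0$, the map $H^2_Z(\cF(k))\to H^2(Y',\cF(k))$
is injective on the elements killed by $I_Z^s$.
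\end{enumerate}
For (D2), note that the global sections of $\cW^2\otimes L'^{-k}$ map onto its
quotient by $I_Z^s$ when $k\ll0$.

If $Z$ is not empty, then (D1) gives obstructions to the lifting of sections in
infinitely many orders. We show that they disappear because $\hE$ is not
commutative.

\begin{lemma}
\label{lem:trace}
There is $e\ge1$ such that the map $H^1_Z(\cQ(k,k-e))\to H^1_Z(\cF(k))$ is zero
for all $k$.
\end{lemma}
\begin{proof}
Fix $z\in Z$. Let $\cA_z$ be the ring of germs along $\f^{-1}(z)$ of sections of
$\cO_X(m)\otimes\cA\otimes\cO_X(-m)$. It acts on the sheaves $\cQ(k,j)$ near $z$.
We need three properties of this ring.
\begin{enumerate}
\item[(i)] There is an operator $\tau\in\cA_z$ of order $-1$ with invertible
principal symbol.
\item[(ii)] There are local coordinates on $Y'$ centered at $z$ whose pull backs
are symbols of elements of $\cA_z$.
\item[(iii)] There are $a,b,\gamma\in\cA_z$ with $[a,b]=\tau\gamma$, where the
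symbol of $\gamma$ is the pull back of a function $\bar\gamma$ with
$\bar\gamma(z)\ne0$.
\end{enumerate}
In case (A), (ii) is clear. For (i) and (iii), trivialize $\cO_X(m)$ and take
$\tau=\pa_1^{-1}$, $a=\pa_2\tau$, $b=x_2$ in suitable coordinates.

In case (B), the Lie algebra $\fg$ acts on $\cO_X(m)$. Let $z=[\lambda]$, choose
$\xi\in\fg$ with $\lambda(\xi)\ne0$, and put $\tau=\xi^{-1}$. The operators
$\eta\tau$ with $\eta\in\ker\lambda$ give (ii). The rank of the alternating form
$\lambda([\ ,\ ])$ is the dimension of the orbit of $\lambda$, which exceeds $2$.
Hence $\lambda([\eta,\zeta])\ne0$ for some $\eta,\zeta\in\ker\lambda$. For
$a=\eta\tau$ and $b=\zeta\tau$ we have
$$\bar\gamma=\big([\eta,\zeta]\,\xi-\eta\,[\xi,\zeta]-\zeta\,[\eta,\xi]\big)/\xi^2,
\qquad\bar\gamma(z)=\lambda([\eta,\zeta])/\lambda(\xi)\ne0.$$

Now put $T_e=H^1_{\{z\}}(\cQ(0,-e))$ and $T=\varprojlim_eT_e$. These are
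$\cA_z$-modules, and each $T_e$ is finite dimensional. Since
$H^0_{\{z\}}(\cF)=0$, the exact sequences
$$0\to\cQ(0,-e)\xrightarrow{\ \tau\ }\cQ(0,-e-1)\to\cF\to0$$
give an exact sequence $0\to T\xrightarrow{\tau}T\to T_1$. Let $\rho$ be the
dimension of $T/\tau T\subset T_1$. Then $T/\tau^2T$ is a free
$\C[\tau]/(\tau^2)$-module of rank $\rho$. We have $\cA_z\tau=\tau\cA_z$ and
$[\cA_z,\tau]\subset\tau^2\cA_z$, so that $\cA_z$ acts on this module
$\C[\tau]/(\tau^2)$-linearly. The only eigenvalue of $\gamma$ on $T_1$ is
$\bar\gamma(z)$. By taking the trace of $[a,b]=\tau\gamma$ over
$\C[\tau]/(\tau^2)$, we obtain
$$0=\tau\,\rho\,\bar\gamma(z).$$
Hence $\rho=0$. Since the spaces $T_e$ are finite dimensional, the image of $T$
in $T_1$ equals that of $T_e$ for large $e$. This proves the claim at $z$ for
$k=0$. Multiplication by $\tau^{-k}$ gives it for all $k$ with the same $e$.
\end{proof}

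\begin{lemma}
\label{lem:local-global}
For each $e\ge1$, the map $H^1_Z(\cQ(k,k-e))\to H^1(Y',\cQ(k,k-e))$ is surjective
for $k\ll0$.
\end{lemma}
\begin{proof}
We use induction on $e$, starting from (D1). Consider the exact sequence
$$0\to\cF(k-e)\to\cQ(k,k-e-1)\to\cQ(k,k-e)\to0$$
and its connecting map $\delta:H^1_Z(\cQ(k,k-e))\to H^2_Z(\cF(k-e))$. The image
of $\delta$ has dimension at most $s=e\dim H^1_Z(\cF)$. At each $z\in Z$ the map
$\delta$ is $\cA_z$-linear, so its image is stable under the local coordinates
in (ii). They commute, and they have no non-zero eigenvalue on an
$\cO_{Y',z}$-module. Hence $I_Z^s$ kills the image of $\delta$. Note that $s$
does not depend on $k$.

Let $k\ll0$ and $x\in H^1(Y',\cQ(k,k-e-1))$. By induction, its image in
$H^1(Y',\cQ(k,k-e))$ comes from a class $y$ with support in $Z$. The class
$\delta y$ vanishes in $H^2(Y',\cF(k-e))$, and thus $\delta y=0$ by (D2).
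Therefore $y$ lifts to $y'\in H^1_Z(\cQ(k,k-e-1))$. The difference of $x$ and the
image of $y'$ comes from $H^1(Y',\cF(k-e))$, and we conclude by (D1).
\end{proof}

\begin{proposition}
\label{prop:lift}
Assume {\rm(A)} or {\rm(B)}. For every sufficiently large $m$, there is $k_2$
such that $V_m(k)\to\Gamma(Y,\cG_m(k))$ is surjective for all $k>k_2$.
\end{proposition}
\begin{proof}
All cohomology groups are taken on $Y'$, and they are finite dimensional. By
Lemmas \ref{lem:trace} and \ref{lem:local-global}, there are $e$ and $k_1$ such
that $H^1(\cQ(k,k-e))\to H^1(\cF(k))$ is zero for $k\le k_1$.

Let $j<k\le k_1$. The map $H^1(\cQ(k,j-e))\to H^1(\cF(k))$ factors through this
zero map. Thus every class in $H^1(\cQ(k,j-e))$ comes from
$H^1(\cQ(k-1,j-e))$. By repeating this, we see that every class in
$H^1(\cQ(k_1,j-e))$ comes from $H^1(\cQ(j,j-e))$. Hence
\begin{equation}
\label{eq:prozero}
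H^1(\cQ(k_1,j-e))\to H^1(\cQ(k_1,j))\quad\text{is zero for all }j\le k_1.
\end{equation}

Let $k\ge k_1$ and $t\in\Gamma(\cQ(k,k_1))$. The obstructions to lifting $t$ to
$\Gamma(\cQ(k,j))$ lie in the groups $H^1(\cQ(k_1,j))$ and are compatible as $j$
decreases. They vanish by \eqref{eq:prozero}. The lifts form an inverse system
of non-empty finite dimensional affine spaces, and its limit is not empty.
Since $\cN$ is complete, $V_m(k)\to\Gamma(\cQ(k,k_1))$ is surjective.

For large $k$ we have $H^1(\cF(k))=0$, so that
$H^1(\cQ(k-1,k_1))\to H^1(\cQ(k,k_1))$ is surjective. The dimensions stabilize,
and this map is bijective for all $k$ greater than some $k_2\ge k_1$. Then
$\Gamma(\cQ(k,k_1))\to\Gamma(\cF(k))=\Gamma(Y,\cG_m(k))$ is surjective.
\end{proof}

\section{Existence of a system with given singularities}
\label{sec:exist}
We continue to assume (A) or (B). Fix $m\ge m_0$ for which Proposition
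\ref{prop:lift} holds. By replacing $\cN$ with a shift, we may take $k_0=k_2=0$
in Lemma \ref{lem:regular} and Proposition \ref{prop:lift}. For $k\ge0$, the
coherent sheaf
$$P(k)=\pi_*\big(\cN(k)/\cN\big)$$
is a successive extension of $\pi_*\cG(1),\dots,\pi_*\cG(k)$, and hence it is
$m$-regular. By induction on $k$, we have an exact sequence
\begin{equation}
\label{eq:onto}
0\to V_m(0)\to V_m(k)\to\Gamma(X,P_m(k))\to0.
\end{equation}

Let $c$ be as in \eqref{eq:vector}. Let $E(k)$ be the coherent $\cO_X$-submodule
of $\cV$ generated by $V_{m+c}(0)$ and $V_m(k)$, that is, the image of
$$\big(V_{m+c}(0)\otimes\cO_X(-m-c)\big)\oplus
\big(V_m(k)\otimes\cO_X(-m)\big)\to\cV.$$
Note that $E(0)$ contains the submodule generated by $V_{m'}(0)$ for every
$m'\le m+c$. We set
$$F(k)=E(k)+\cD(k)E(0),\qquad M=\bigcup_{k\ge0}F(k)\subset\cV.$$

\begin{lemma}
\label{lem:M}
\begin{enumerate}
\item The natural map $E(k)/E(0)\to P(k)$ is an isomorphism.
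\item We have $\cD(1)E(k)\subset E(k+1)+\cD(1)E(0)$.
\item The sheaf $M$ is a holonomic $\cD_X$-module with the good filtration
$F(k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose a complement $W$ of $V_m(0)$ in $V_m(k)$. By \eqref{eq:onto} and the
$m$-regularity of $P(k)$, the map $W\otimes\cO_X(-m)\to P(k)$ is surjective, and
its kernel is generated by sections of degree $m+1$. The images of these
sections in $V_{m+1}$ lie in $V_{m+1}(0)$. Thus the kernel maps into $E(0)$.

(2) For the same reasons, we have
$$V_{m+c}(k+1)=\Gamma(X,\cO_X(c))\,V_m(k+1)+V_{m+c}(0).$$
Hence \eqref{eq:vector} gives $v(h^{-m}s)\in E(k+1)$ for $s\in V_m(k)$. The
Leibniz rule yields (2).

(3) By (2), we have $\cD(1)F(k)\subset F(k+1)$. For $k\ge1$, the sections
$v(h^{-m}s)$ with $s\in V_m(k)$ generate $E(k+1)/E(k)=\pi_*\cG(k+1)$, by Lemma
\ref{lem:regular} (1). Thus $\cD(1)F(k)=F(k+1)$ for $k\ge1$, and $M$ is coherent.
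It is holonomic by Proposition \ref{prop:kernel}.
\end{proof}

Let $\cN'$ be the lattice of $\mu M$ given by $F(k)$. The morphism
$\e:\mu M\to\cM$ maps $\cN'$ into $\cN$. By Lemma \ref{lem:M} (2), the union of
the $E(k)$ is stable under vector fields up to an error of bounded order. We use
the description of microlocalization by truncated Rees modules, as in
\cite[\S4]{PR}, to see that this error is invisible on $Y$.

\begin{lemma}
\label{lem:split}
There is a morphism $\sigma:\cM\to\mu M$ with $\e\sigma=\id$.
\end{lemma}
\begin{proof}
Put $R=\bigoplus_{k\ge0}\cD(k)$ and $\widehat R=\bigoplus_{k\in\Z}\hE(k)$. For a
graded $R$-module $S$, let $\widetilde S$ be the degree zero part of
$\widehat R\otimes_{\pi^{-1}R}\pi^{-1}S$. This is a right exact functor to
$\cA$-modules. For $l\ge e\ge1$, consider the graded $R$-module
$$S_{e,l}=\bigoplus_{k\ge l}\pi_*\big(\cN(k)/\cN(k-e)\big).$$
We claim that the natural map $\widetilde S_{e,l}\to\cN/\cN(-e)$ is bijective.
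For $e=1$, this is Serre's description of $\cG$ by the module
$\bigoplus_{k\ge l}\pi_*\cG(k)$. The general case follows by induction from the
right exactness and the exact sequences
$$0\to\bigoplus_{k\ge l}\pi_*\cG(k-e)\to S_{e+1,l}\to S_{e,l}\to0
\qquad(l\ge e+1).$$

By Lemma \ref{lem:M} (1), the degree $k$ part of $S_{e,l}$ is $E(k)/E(k-e)$. The
inclusions $E(k)\subset F(k)$ therefore give a map
$$\beta:S_{e,l}\to\bigoplus_{k\ge l}\pi_*\big(\cN'(k)/\cN'(k-e)\big).$$
It is $R$-linear. Indeed, for $v\in\cD(1)$ and $x\in E(k)$, write $vx=x'+y$ with
$x'\in E(k+1)$ and $y\in\cD(1)E(0)$. Since $k\ge e$, the images of $y$ lie in
$\cN(k+1-e)$ and in $\cN'(k+1-e)$. Thus $v$ sends the class of $x$ to that of
$x'$ on both sides.

Consequently $\beta$ induces an $\cA$-linear map
$\sigma_e:\cN/\cN(-e)\to\cN'/\cN'(-e)$. It sends the class of $p\,\e(x)$ to that
of $px$ for $p\in\hE(-k)$, $x\in E(k)$ and $k\ge l$. This formula for large $k$
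characterizes $\sigma_e$. Hence the maps $\sigma_e$ are independent of $l$, are
compatible with each other, and satisfy $\e\sigma_e=\id$. Take their inverse
limit, and extend the scalars to $\hE$.
\end{proof}

We can now state the main theorems.

\begin{theorem}
\label{th:exist}
Let $X$ be a smooth projective variety of dimension $n\ge3$, and let $\cM$ be a
singular datum on whose support $L$ is ample. Then $\cM$ has a minimal
realization $M$, unique up to a unique isomorphism. We have
$$\mu M\simeq\cM\oplus\cK,$$
where $\cK$ has no non-zero coherent submodule with nef support. If $T_X$ is
nef, then $\mu M\simeq\cM$.
\end{theorem}
\begin{proof}
Lemmas \ref{lem:M} and \ref{lem:split} give a realization, and Lemma
\ref{lem:minimal} gives a minimal one. It is unique by Theorem \ref{th:unique}.
By (M1) it embeds in $\cV$, and Proposition \ref{prop:kernel} applies to
$\cK=\ker\e$.
\end{proof}

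For example, on an abelian variety of dimension $\ge3$, every singular datum
whose support has a finite Gauss map is isomorphic to some $\mu M$.

\begin{theorem}
\label{th:flag}
Let $X$ be a flag variety of a simple group not of type $A_1$, $A_2$ or $B_2$.
Then $\mu$ is an equivalence from the category of holonomic $\cD_X$-modules,
modulo direct sums of $\cO_X$, to the category of singular data.
\end{theorem}
\begin{proof}
Since $X$ is simply connected, every connection is a direct sum of copies of
$\cO_X$. The functor is fully faithful by Corollary \ref{cor:faithful}. Every
singular datum satisfies (B). Hence Lemmas \ref{lem:M} and \ref{lem:split} give
$M\subset\cV$ such that $\e$ is surjective. It is injective by Proposition
\ref{prop:kernel}.
\end{proof}

\section{Regular singular systems}
\label{sec:examples}
Let $\cE\subset\hE$ be the sheaf of convergent microdifferential operators. We
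use three known results.
\begin{enumerate}
\item[(R1)] A regular holonomic $\cE$-module has a global lattice stable under
the operators of order one whose symbols vanish on its support
\cite[Theorem 5.1.6]{KK}.
\item[(R2)] The functor $\hE\otimes_\cE-$ is fully faithful on regular holonomic
modules \cite[Theorem 6.1.3]{KK}.
\item[(R3)] If $\La$ is smooth, then regular holonomic $\cE$-modules supported on
$\La$ are equivalent to local systems, twisted by half-forms, on the
$\C^\times$-bundle $\widetilde\La\subset T^*X$ over $\La$; see \cite{K1},
\cite{DS}.
\end{enumerate}
Note also that $M$ is regular if $\mu M$ is the formal completion of a regular
holonomic $\cE$-module. Indeed, regularity means that a lattice becomes locally
stationary under repeated application of the operators in (R1). This can be
tested over $\cA$, which is faithfully flat over $\cE(0)$. Thus Theorem
\ref{th:flag} gives the following.

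\begin{cor}
Let $X$ be as in Theorem \ref{th:flag}. Then regular holonomic $\cD_X$-modules,
modulo direct sums of $\cO_X$, are equivalent to regular holonomic $\cE$-modules
on $P^*X$. For a connected smooth Legendrian subvariety $\La$, the irreducible
regular holonomic systems $M$ with $\La(M)=\La$ correspond bijectively to the
irreducible twisted local systems on $\widetilde\La$.
\end{cor}

In two variables, positivity is a numerical condition.

\begin{cor}
\label{cor:surface}
Let $C$ be an irreducible curve on a smooth projective surface $X$, whose
singular points are $\delta$ nodes and $\kappa$ ordinary cusps. Let $\La_C$ be
its conormal variety. Suppose that
$$C^2>2\delta+3\kappa.$$
Then an irreducible regular holonomic system $M$ which has $\La_C$ as a connected
component of $\La(M)$ is determined by its twisted local system on
$\widetilde\La_C$.
\end{cor}
\begin{proof}
The curve $\La_C$ is the normalization of $C$; let $g$ be its genus. The bundle
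$L|_{\La_C}$ is the quotient of $\pi^*T_X$ by the saturation of $T_{\La_C}$. Its
degree is
$$-K_X\cdot C+2g-2-\kappa=C^2-2\delta-3\kappa>0.$$
Apply Corollary \ref{cor:simple} and (R3).
\end{proof}

Nori \cite{No} showed that the kernel of $\pi_1(X-C)\to\pi_1(X)$ is abelian under
the stronger condition $C^2>2\delta+6\kappa$. The condition of Corollary
\ref{cor:surface} holds for every irreducible plane curve with nodes and cusps,
since $L$ is ample on $P^*\P^2$. For the same reason, Corollary \ref{cor:simple}
applies to every non-trivial irreducible system on $\P^2$. It includes the
minimal extension of the system of rank $9$ in \cite{KMO} whenever the monodromy
is irreducible.

\begin{remark}
The following examples show the limits of our theorems.
\begin{enumerate}
\item \emph{Uniqueness needs positivity.} Take two non-isomorphic irreducible
local systems on $\P^1$ minus four points with the same local monodromies. Pull
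back the corresponding irreducible regular systems to $\P^1\times\P^{n-1}$. They
have isomorphic singular data, and $L$ is trivial on the support.

\item \emph{Existence fails for $n=2$.} Let $C\subset\P^2$ be a cuspidal cubic.
Then $\widetilde\La_C$ has the homotopy type of a lens space, so that
$H^2(\widetilde\La_C,\C^\times)=0$. By (R3), there is a regular singular datum
$\cM$ of multiplicity one on $\La_C$. Suppose that it has a realization. By Lemma
\ref{lem:minimal} and Proposition \ref{prop:kernel}, we have $\cM\simeq\mu M$ for
some $M$, and we may take $M$ irreducible and regular. Let $r$ be its generic
rank. The cusp has multiplicity $2$, so Kashiwara's index formula shows that the
solution complex has Euler characteristic $r-2$ there. If $r=0$, this complex is
a shifted constant sheaf of rank one on $C$, which gives $-1$. If $r>0$, then
$r=1$ and the monodromy is a primitive cube root of unity, since
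$\pi_1(\P^2-C)=\Z/3\Z$. This is not a root of the Alexander polynomial $t^2-t+1$
of the cusp, so the stalk there vanishes. Both cases are contradictory.

\item \emph{The summand $\cK$ can be non-zero.} Let $X=\P(\cO\oplus\cO(2))$ over
$\P^{n-1}$ with $n\ge3$. Let $E$ be its negative section and $H$ the pull back of
a hyperplane. Take general $D_1,D_2\in|E+2H|$ and rational functions $f$ and $g$
with divisors $D_1-D_2$ and $D_1-E-2H$. For irrational $\alpha$, let $M$ be the
minimal extension of the system satisfied by $f^\alpha\sqrt g$. The part $\cM$ of
$\mu M$ over $D_1\cup D_2$ is a direct summand, and $L$ is ample on its support.
By Theorem \ref{th:unique}, the minimal realization of $\cM$ is $M$. Hence every
realization of $\cM$ is singular along $E$.
\end{enumerate}
\end{remark}

\end{document}
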